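\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]{\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\newtheorem{innercustomcor}{Corollary}
\newenvironment{customcor}[1]{\renewcommand\theinnercustomcor{#1}\innercustomcor}{\endinnercustomcor}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\USS}{\widetilde{\mathbb{S}}}
\newcommand{\cat}{\mathrm{CAT}(0)}
\newcommand{\aut}{\mathsf{Aut}}
\newcommand{\unt}{\mathcal{U}}
\newcommand{\uaut}{\mathcal{U}\mathsf{Aut}}
\newcommand{\gen}[1]{\left\langle #1 \right\rangle}
\newcommand{\supp}{\mathrm{supp}}
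\newcommand{\Br}{\mathrm{Br}}
\renewcommand{\emptyset}{\varnothing}

\title{Whitehead's problem for right-angled Artin groups in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every right-angled Artin group, the automorphic orbit of a tuple of conjugacy classes contains only polynomially many tuples of minimal length. It follows that automorphic equivalence is decidable in polynomial time. Both results hold for the full automorphism group, twists included, and also for its untwisted and relative subgroups. In the spine of untwisted outer space, the marked Salvetti complexes minimizing the length of a tuple form polynomially many orbits under its stabilizer.
\end{abstract}

\maketitle

\section{Introduction}

Whitehead (\cite{whitehead}) gave an algorithm deciding whether two tuples of conjugacy classes in a free group differ by an automorphism. It first shortens both tuples as much as possible, which is fast. It then explores all the tuples of minimal length in the orbit, and the cost of this second phase is the number of such tuples. Myasnikov and Shpilrain (\cite{ms}) conjectured that for a cyclic word this number is polynomial in the length. They proved it in rank two, where Khan (\cite{khan}) found the sharp bound. Lee (\cite{lee1}, \cite{lee2}) obtained a polynomial bound in every rank, assuming that distinct generators occur different numbers of times in the word.

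Whitehead's method, \emph{peak reduction}, is also at the root of the theory of automorphisms of a right-angled Artin group $A_\Gamma$. Day (\cite{day1}) extended it to the untwisted subgroup $\uaut(A_\Gamma)$. Charney, Stambaugh, and Vogtmann (\cite{csv}) used it to build a contractible \emph{spine} $K_\Gamma$ for the outer untwisted group $\unt(A_\Gamma)$, which Abgrall (\cite{spatial}) described in terms of hyperplane collapses. Geometrically, Whitehead's algorithm explores the part of $K_\Gamma$ where the length of a tuple is smallest. Abgrall (\cite{relative}) and Corrigan (\cite{corrigan}) proved that the untwisted stabilizer of the tuple acts cocompactly on a contractible subcomplex of $K_\Gamma$. Twists are harder to handle, since with them peak reduction can fail for every finite generating set (\cite{day1}, Proposition~C). Using an infinite generating set, Day (\cite{day2}) proved that the orbit problem for all of $\aut(A_\Gamma)$ is decidable. These finiteness and decidability theorems do not come with a polynomial bound.

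\bigskip

In this paper, we obtain such a bound for every graph $\Gamma$. The \emph{length} $|w|$ of a finite tuple $w$ of conjugacy classes is the total length of cyclically reduced representatives. The tuple is \emph{minimal} when no automorphism shortens it.

\begin{customthm}{\ref{count}}
For every finite simple graph $\Gamma$, there is a constant $C$ such that the $\aut(A_\Gamma)$-orbit of any tuple $w$ of conjugacy classes contains at most $C(|w|+1)^C$ minimal tuples.
\end{customthm}

\begin{customthm}{\ref{algorithm}}
For every finite simple graph $\Gamma$, there is a polynomial-time algorithm which, given two tuples of conjugacy classes of $A_\Gamma$, finds an automorphism sending the first to the second or reports that none exists.
\end{customthm}

Both theorems also hold for $\uaut(A_\Gamma)$, and for the group of automorphisms preserving the conjugacy classes of given standard subgroups. The algorithm applies to tuples of elements as well (Corollary~\ref{variants}). The untwisted case has the following geometric form.

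\begin{customcor}{\ref{spine}}
Let $w$ be a tuple of conjugacy classes, and let $K_w\subseteq K_\Gamma$ be the union of the stars of the marked Salvetti complexes in which $w$ is shortest. Modulo the stabilizer of $w$ in $\unt(A_\Gamma)$, the number of simplices of $K_w$ is bounded by a polynomial in $|w|$ depending only on $\Gamma$.
\end{customcor}

The degree has to depend on $\Gamma$: in the free group of rank $r$, it is at least $2r-3$ (\cite{lee2}, Theorem~1.3). We make no attempt to optimize it.

The proof is an induction on the set $\Delta$ of generators allowed as multipliers. Its main tool is a straightening lemma, obtained by applying Day's theorem to a perturbation of $w$ in a larger right-angled Artin group. When $\Delta$ is connected in a suitable sense, this lemma breaks an automorphism into a bounded number of factors with fewer multipliers and a last factor of a simple form, whose effect we control by counting hyperplanes. Otherwise $A_\Delta$ is a free product, and we study the free splittings of $A_\Delta$ that $w$ crosses least often. Two such splittings can only cross along a surface whose boundary carries $w$, and mapping classes of that surface fix $w$.

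Several ideas come from earlier work. Treating the least frequent generators first is the strategy of Lee. Minimum cuts were applied to Whitehead's algorithm by Roig, Ventura, and Weil (\cite{rvw}), and to line patterns by Cashen and Macura (\cite{cashenmacura}). The behaviour of crossing minimum cuts goes back to Dinitz, Karzanov, and Lomonosov (\cite{dkl}). The surfaces appear in Guirardel's core (\cite{core}), and adding cone vertices to $\Gamma$ to control standard subgroups is a device of Day and Wade (\cite{daywade}).

\bigskip

Section~\ref{background} gathers the results we use. In Section~\ref{straightening} we prove the straightening lemma. In Section~\ref{counting} we bound the effect of two elementary families of automorphisms. Section~\ref{thin} deals with free products, and Section~\ref{main} contains the induction and its consequences.

\section{Background}\label{background}

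The graph $\Gamma$, with vertex set $V$, is fixed. A quantity is \emph{bounded} if it is bounded in terms of $\Gamma$ only, and \emph{polynomial} in $n$ if it is at most $C(n+1)^C$ with $C$ bounded. We identify subsets of $V$ with full subgraphs.

\subsection{Right-angled Artin groups}

Elements of $V^\pm=V\sqcup V^{-1}$ are \emph{letters}. We write $lk(v)$ for the set of neighbours of $v$, and $st(v)=lk(v)\cup\{v\}$. For $\Lambda\subseteq V$, $A_\Lambda$ is the \emph{standard subgroup} generated by $\Lambda$, and $lk(\Lambda)$ is the set of vertices adjacent to every vertex of $\Lambda$. The word length of an element $g$ is $|g|$, and lengths of tuples are sums. Any word can be reduced, or cyclically reduced, by commutations and cancellations. The number of occurrences of $v^{\pm1}$ in the result is well defined, and $|\cdot|_\Lambda$ denotes the sum of these numbers over $v\in\Lambda$. The \emph{support} $\supp(g)$ is the set of generators occurring in a reduced word for $g$. We use the following facts.
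\begin{itemize}
\item If $g\neq1$ is cyclically reduced and $\supp(g)$ is the join of $r$ graphs which are not joins, the centralizer of $g$ is $\ZZ^r\times A_{lk(\supp(g))}$. The centralizer of $v\in V$ is $A_{st(v)}$ (\cite{servatius}).
\item Chains of centralizers have bounded length, because $A_\Gamma$ is linear (\cite{dj}).
\item Conjugacy is decidable in polynomial time (\cite{cgw}).
\item For every automorphism $\varphi$, there is a graph automorphism $\sigma$ such that $\sigma(v)$ occurs in the cyclic reduction of $\varphi(v)$ for all $v\in V$ (\cite{laurence}, Corollary to Lemma~4.5).
\end{itemize}

The group $A_\Gamma$ is the vertex set of the universal cover $\USS$ of the Salvetti complex, a $\cat$ cube complex. Hyperplanes of $\USS$ are labelled by $V$, and hyperplanes with the same label are never transverse. Geodesic edge paths read reduced words, and cross exactly the hyperplanes separating their endpoints. The nearest-point projection to a halfspace maps geodesics to geodesics, by deleting the edges dual to hyperplanes that do not cross the halfspace.

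\begin{lm}\label{rotations}
The number of elements obtained from $g$ by successive length-preserving conjugations by letters is polynomial in $|g|$.
\end{lm}
\begin{proof}
Write $g=rhr^{-1}$, reduced, with $h$ cyclically reduced. Each such conjugation either fixes $g$, or keeps $r$ and moves a letter from one end of $h$ to the other. Treating the factors separately, assume that $\supp(h)$ is not a join. The resulting words are read off from the ways of cutting the bi-infinite partially commutative word $\cdots hhh\cdots$ in two. A cut is determined by its position among the occurrences of each generator. For non-commuting generators these positions are within one period of each other. As non-commutation connects $\supp(h)$, there are polynomially many cuts modulo the period.
\end{proof}

\subsection{Peak reduction}

A \emph{permutation} is an automorphism preserving $V^\pm$. Permutations preserve lengths and form a finite group. The \emph{class} of $a\in V$ is the clique $[a]=\{b\mid st(b)=st(a)\}$. A subset of $V$ is \emph{saturated} if it is a union of classes. Stars are saturated.

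\begin{defi}
For $\Delta\subseteq V$ saturated, $\aut_\Delta$ is the group of automorphisms $\varphi$ with $\varphi(A_\Delta)=A_\Delta$ and $\varphi(y)\in A_\Delta\, y\,A_\Delta$ for all $y\in V\setminus\Delta$. A \emph{Whitehead automorphism} with \emph{multiplier class} $[a]$ is an element of $\aut_{[a]}$.
\end{defi}

We have $\aut_V=\aut(A_\Gamma)$, and $\aut_{\Delta'}\leq\aut_\Delta$ when $\Delta'\subseteq\Delta$. An element $\varphi$ of $\aut_\Delta$ preserves $|\cdot|_y$ for each $y\notin\Delta$, on elements and on conjugacy classes, since neither $\varphi$ nor $\varphi^{-1}$ can increase it.

Whitehead automorphisms in this sense are the generalized Whitehead automorphisms of \cite{day2}. By \cite{day2}, Lemma~3.1, an element of $\aut_{[a]}$ amounts to an arbitrary choice of the following data, where $u,u'$ denote elements of $A_{[a]}\simeq\ZZ^r$.
\begin{itemize}
\item A matrix $M\in GL_r(\ZZ)$ acting on $A_{[a]}$.
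\item An image $vu$ for each $v\notin[a]$ with $st(v)\subseteq st(a)$. The other vertices of $st(a)\setminus[a]$ are fixed.
\item An image $uvu'$ for each component $\{v\}$ of $\Gamma\setminus st(a)$ with one vertex.
\item A conjugating element $u$ for each other component of $\Gamma\setminus st(a)$.
\end{itemize}
These data form a bounded number of integer \emph{parameters}.

\begin{thm}[\cite{day2}, Theorem~1.3]\label{day}
Let $z$ be a tuple of conjugacy classes in a right-angled Artin group. Every automorphism is a product $\beta_m\cdots\beta_1$ of permutations and Whitehead automorphisms such that the sequence $|\beta_i\cdots\beta_1z|$, $0\leq i\leq m$, first strictly decreases, then is constant, then strictly increases. Each of these three phases may be empty.
\end{thm}

In particular, a tuple which is not minimal is shortened by a Whitehead automorphism. Two minimal tuples in one orbit are connected through minimal tuples by permutations and Whitehead automorphisms.

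\section{Straightening automorphisms}\label{straightening}

Let $w$ be a minimal tuple. An automorphism $\varphi$ is \emph{level} (for $w$) when $\varphi w$ is minimal. The next lemma shortens an auxiliary tuple of elements without leaving the set of minimal tuples.

\begin{lm}[Straightening]\label{straighten}
Let $g$ be a finite tuple of elements of $A_\Gamma$, and $\varphi$ a level automorphism with $|\varphi g|<|g|$. There is a level Whitehead automorphism $\alpha$ with $|\alpha g|<|g|$, which preserves every standard subgroup preserved by $\varphi$. If $\varphi\in\aut_\Delta$, the multiplier class of $\alpha$ lies in $\Delta$.
\end{lm}
\begin{proof}
Enlarge $\Gamma$ by an isolated vertex $t$ and, for each $\Lambda$ with $\varphi(A_\Lambda)=A_\Lambda$, by two \emph{cone} vertices with link $\Lambda$. Each new vertex is alone in its class. Extend $\varphi$ by fixing the new vertices. Let $z_0$ consist of $w$, of $[t]$, and of the conjugacy classes $[tc]$, $[tc^{-1}]$ for each cone $c$. Let $z_1$ consist of the conjugacy classes $[tg_i]$, $[tg_i^{-1}]$. Let $z$ be made of $z_1$ and of $|z_1|+1$ copies of $z_0$. Since $\varphi$ shortens $z$, so does some Whitehead automorphism $\widehat\alpha$ of the larger group.

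The multiplier of $\widehat\alpha$ is not a new vertex $s$. Otherwise only $|z|_s$ could change. The letter $s$ occurs only in $[t]$, which cannot become shorter, and in pairs $[th],[th^{-1}]$ where it appears twice in total. After applying $\widehat\alpha$, the exponent sums of $s$ in such a pair have the form $\pm1+m$ and $\pm1-m$, so $s$ still appears at least twice.

Hence the multiplier class lies in $V$, and $\widehat\alpha$ restricts to a Whitehead automorphism of $A_\Gamma$. It shortens neither $w$, which is minimal, nor the other entries of $z_0$, which have no letter in $V$. Given the number of copies, it lengthens none of them either. Since $[t]$ keeps length $1$, we may compose $\widehat\alpha$ with a conjugation by a product of multipliers so that it fixes $t$. Since $[tc]$ keeps length $2$, it then fixes every cone $c$. Its restriction $\alpha$ to $A_\Gamma$ is level and shortens $g$. It preserves the centralizer of each cone in $A_\Gamma$, which is the corresponding $A_\Lambda$.

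If $\varphi\in\aut_\Delta$, then $\alpha$ preserves $A_{V\setminus\{y\}}$ for all $y\notin\Delta$. If its multiplier class were disjoint from $\Delta$, it would map each generator to itself or to its inverse, and could not shorten $g$.
\end{proof}

\begin{cor}\label{generation}
The group $\aut_\Delta$ is generated by the permutations it contains and the groups $\aut_{[a]}$ for $a\in\Delta$.
\end{cor}
\begin{proof}
Apply the lemma repeatedly, with $w$ empty, starting from $g=\varphi^{-1}(V)$. When the process stops, all entries of $g$ are letters.
\end{proof}

We say that an automorphism $\theta$ is \emph{straight} on $E\subseteq V$ when $\theta^{-1}(E)\subseteq V^\pm$.

\begin{lm}[Extending straightness]\label{extend}
Let $\theta\in\aut_\Delta$ be level, and straight on $E$. Let $E'\subseteq V$, and let $\Delta'\subseteq\Delta$ be saturated. Assume one of the following:
\begin{enumerate}
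\item No vertex of $\Delta\setminus\Delta'$ occurs in the tuple $\theta^{-1}(E')$.
\item $E'=\Delta=\Delta'\sqcup\{a\}$, and $|\theta^{-1}(\Delta)|_a=1$.
\end{enumerate}
Then $\theta=\theta'\psi$, where $\psi\in\aut_{\Delta'}$ is level, and $\theta'$ is straight on $E\cup E'$ and preserves every standard subgroup preserved by $\theta$.
\end{lm}
\begin{proof}
Let $g$ consist of $\theta^{-1}(E')$ and of more than $|\theta^{-1}(E')|$ copies of $\theta^{-1}(E)$. If $\theta$ is not straight on $E'$, it shortens $g$, and Lemma~\ref{straighten} provides $\alpha$ with multiplier class in $\Delta$. This $\alpha$ must keep $\theta^{-1}(E)$ made of letters and shorten $\theta^{-1}(E')$. So some multiplier occurs in $\theta^{-1}(E')$, and in Case~(1) the multiplier class lies in $\Delta'$. In Case~(2) the multiplier is not $a$, since $\alpha\theta^{-1}(\Delta)$ generates $A_\Delta$ and must still involve $a$. In both cases the assumptions hold for $\theta\alpha^{-1}$ and the minimal tuple $\alpha w$. We conclude by induction on $|\theta^{-1}(E')|$.
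\end{proof}

\section{Two counting lemmas}\label{counting}

\subsection{One multiplier class}

We use a standard fact of integer linear algebra (\cite{schrijver}, Chapters~4, 5 and 17). For a linear system with a bounded number of unknowns and integer coefficients polynomial in $n$, the integer solutions, if any, have a base point and a lattice basis with polynomial entries. Likewise, a direct summand of $\ZZ^r$, with $r$ bounded, which has a basis with polynomial entries has a complement with such a basis.

\begin{lm}\label{oneclass}
Let $z$ be a tuple of conjugacy classes, and $\alpha\in\aut_{[a]}$ with $|\alpha z|\leq|z|=n$. Then $\alpha z=\alpha'z$ for some $\alpha'\in\aut_{[a]}$ whose parameters are polynomial in $n$.
\end{lm}
\begin{proof}
Cut cyclically reduced words for $z$ into \emph{gaps} at the letters outside $st(a)$. A word with no such letter is a single gap. The letters of $[a]$ in each gap can be collected into a vector of $\ZZ^r$, and these vectors are the columns of a matrix $U$. The only effect of $\alpha$ is to replace $U$ with $U'=MU+NY$. Here $N$ collects the parameters other than $M$. The matrix $Y$ has a bounded number $m$ of rows and entries at most $n+2$: it records the letters bounding each gap and the exponent sums inside it. Letters of $[a]$ cannot cancel between different gaps, and no other letter can cancel. So the entries of $U'$ are at most $n$.

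Let $\Lambda$ be the lattice of rows $x\in\ZZ^r$ such that $xU\in\ZZ^mY$. It suffices to find $M'\in GL_r(\ZZ)$ with polynomial entries whose rows are congruent to those of $M$ modulo $\Lambda$, since $N'$ can then be obtained from a linear system. The lattice $\Lambda$ has polynomial index $q$ in a direct summand $K$. After a polynomial change of coordinates on rows, $K$ is defined by the vanishing of the first $s$ coordinates. Each row of $M$ is congruent modulo $\Lambda$ to a polynomial vector, so the first $s$ columns of $M$ are polynomial. Complete them into a polynomial matrix $M_1\in GL_r(\ZZ)$, so that
\[M=M_1\begin{pmatrix}I_s&X\\0&D\end{pmatrix},\qquad D\in GL_{r-s}(\ZZ).\]
Modulo $q$, and up to the sign of a column, $D$ is a product of a bounded number of elementary matrices. So we can replace $X$ and $D$ with polynomial matrices congruent to them modulo $q$, keeping $D$ invertible. This changes the rows of $M$ by elements of $qK\subseteq\Lambda$.
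\end{proof}

\subsection{Sliding}

Let $\Xi$ be a finite graph with a bounded number of vertices. A \emph{labelling} $g$ assigns an element $g_e\in A_\Gamma$ to each oriented edge, with $g_{\bar e}=g_e^{-1}$. Its length $|g|$ is the sum of the $|g_e|$ over unoriented edges. Given $\Delta\subseteq V$ and a family $p=(p_i)$ of elements of $A_\Delta$ indexed by the vertices, define $g^p$ by $g^p_e=p_i^{-1}g_ep_j$ for $e$ going from $i$ to $j$.

\begin{pro}\label{sliding}
Assume that $|g|$ and the number of edges of $\Xi$ are at most $n$, and that $|g^p|\geq|g|$ for all $p$. Then the number of labellings $g^p$ with $|g^p|=|g|$ is polynomial in $n$.
\end{pro}

We first bound the length of conjugators.

\begin{lm}\label{conjugator}
If two tuples of elements $(k_j)$, $(k'_j)$, with entries of length at most $n$, are simultaneously conjugate, they are conjugate by an element of length polynomial in $n$.
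\end{lm}
\begin{proof}
Let $p$ be a shortest element with $p^{-1}k_jp=k'_j$ for all $j$, and let $1=q_0,\dots,q_R=p$ be a geodesic. Fix $k=k_j$, and consider the elements $q_s^{-1}kq_s$. Suppose that the length increases from $s$ to $s+1$. Let $H$ be the hyperplane separating $q_s$ from $q_{s+1}$, with halfspace $H^+\ni q_{s+1}$. There is a geodesic from $q_{s+1}$ to $kq_{s+1}$ crossing $H$ first and $kH$ last. These hyperplanes are distinct and not transverse, so $H^+\cap kH^+=\emptyset$. As $p\in H^+$, the hyperplane $H$ separates $p$ from $kp$. Hence the length increases at most $n$ times, and symmetrically it decreases at most $n$ times. By Lemma~\ref{rotations}, $q_s^{-1}kq_s$ takes polynomially many values.

Choose a bounded set $J$ of indices such that $(k_j)_{j\in J}$ has the same centralizer as the whole tuple. The tuples $(q_s^{-1}k_jq_s)_{j\in J}$ take polynomially many values. They are pairwise distinct, because a coincidence at $s<s'$ would make $q_sq_{s'}^{-1}p$ a shorter conjugator.
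\end{proof}

\begin{proof}[Proof of Proposition~\ref{sliding}]
We may assume that $\Xi$ is connected, with $m$ vertices. For each labelling to be counted, choose $p$ realizing it with $\sum|p_i|$ minimal.

\emph{The $|p_i|$ are bounded by a polynomial $R$.} For this step only, add to $\Gamma$ two non-adjacent vertices with link $\Delta$. Add at each vertex of $\Xi$ two loops labelled by them. Any family in the larger group which preserves the labels of these loops lies in $A_\Delta$. Using a spanning tree of $\Xi$, the families taking $g$ to a given labelling correspond to the solutions $p_i$, for one vertex $i$, of a simultaneous conjugacy problem with entries of length at most $2n+1$. Each other $p_j$ then has length at most $|p_i|+2n$. So Lemma~\ref{conjugator} applies.

\emph{The hyperplanes separating $1$ from $p_i$ lie in a polynomial set independent of $p$.} Let $\widetilde\Xi$ be the universal cover, with deck group $\Pi$, and $v_0$ a lift of $i$. Reading labels from $v_0$ defines a homomorphism $\rho\colon\Pi\to A_\Gamma$ and an equivariant map $v\mapsto x_v\in A_\Gamma$, with $x_{v_0}=1$. Set $x'_v=x_vp_j$ for $v$ a lift of $j$. The labels $g$ and $g^p$ are read between consecutive $x_v$ and consecutive $x'_v$ respectively. Let $\mathfrak W$ be the set of hyperplanes $H$ satisfying one of the following:
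\begin{enumerate}
\item $H$ separates $1$ from $x_v$, for some $v$ with $d(v_0,v)\leq m$.
\item $H$ separates $1$ from a vertex of length at most $R$, and some $\rho(\gamma)$ with $d(v_0,\gamma v_0)\leq2m$ maps a halfspace of $H$ properly into itself.
\end{enumerate}
There are polynomially many $v$ and $\gamma$. For a given $k=\rho(\gamma)$, each $\gen k$-orbit of hyperplanes as in (2) is a chain, and has a member separating $1$ from $k$. At most $2R$ members of the chain separate $1$ from a vertex of length at most $R$. So $\mathfrak W$ has polynomial cardinality.

Assume that $H\notin\mathfrak W$ separates $1\in H^-$ from $p_i\in H^+$. Let $U$ be the component of $v_0$ in the full subgraph of $\widetilde\Xi$ on $\{v\mid x'_v\in H^+\}$. Suppose that $u$ and $\gamma u$ lie in $U$, within distance $m$ of $v_0$. As (1) fails, $H$ separates $x_u$ from $x'_u$, and $x_{\gamma u}$ from $x'_{\gamma u}$. So $H$ and $\rho(\gamma)H$ both separate $x_{\gamma u}$ from $x'_{\gamma u}$, and $H^+$, $\rho(\gamma)H^+$ are nested. As (2) fails, they are equal, and $\gamma U=U$.

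Let $\Pi_0$ be the group of elements preserving both $U$ and $H^+$. Any $m+1$ vertices include two in the same $\Pi$-orbit. Applying this to the beginning of a geodesic from $v_0$, we see that every vertex of $U$ has a $\Pi_0$-translate at distance less than $m$ from $v_0$. Consequently, two $\Pi$-translates of $U$ are disjoint unless they differ by $\Pi_0$. Moreover, $x_v\in H^-$ whenever $v$ is in $U$ or adjacent to $U$.

For $v\in\gamma U$, let $x''_v$ be the projection of $x'_v$ to $\rho(\gamma)H^-$. For the other vertices set $x''_v=x'_v$. This is equivariant, and $x''_v$ lies on a geodesic from $x'_v$ to $x_v$. So $x''$ comes from a family $p''$ in $A_\Delta$ with $\sum|p''_j|<\sum|p_j|$. An edge inside $U$ does not get longer, and keeps its label if it keeps its length. Consider an edge from $v\in U$ to $u\notin U$. Every hyperplane crossed by the move of $x'_v$ or of $x'_u$ separates $x'_v$ from $x'_u$, so no new separating hyperplane appears. Also $H$ no longer separates: $x''_v\in H^-$, and $x''_u$ lies between the vertices $x'_u$ and $x_u$ of $H^-$. Such an edge would get strictly shorter. Since $|g^{p''}|\geq|g^p|$, there is no such edge and $g^{p''}=g^p$. This contradicts the choice of $p$.

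Finally, $p_i$ is determined by the last hyperplane of each label separating it from $1$. So it takes at most $(|\mathfrak W|+1)^{|V|}$ values.
\end{proof}

\section{Thin splittings}\label{thin}

In this section, $\Delta$ is non-empty and saturated, and has no \emph{central} vertex, that is, no vertex $a$ with $\Delta\subseteq st(a)$. Set $G=A_\Delta$ and $L=lk(\Delta)$. Let $B$ be the union of the components of $\Gamma\setminus L$ that meet $\Delta$. Those with at least two vertices are the \emph{blocks} $B_j$, and we set $G_j=A_{B_j\cap\Delta}$. The others are single vertices of $\Delta$, called \emph{free} vertices. Thus $G$ is the free product of the $G_j$ and of the free group on the free vertices.

Each component of $\Gamma\setminus L$ disjoint from $\Delta$ defines one \emph{terminal} if it has at least two vertices. It defines two terminals, $y$ and $y^{-1}$, if it is a single vertex $y$. Each letter $y$ of these components thus has a terminal $\tau(y)$. Letters outside $\Delta\cup L$ are called \emph{outer}.

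\begin{lm}\label{form}
Every $\theta\in\aut_\Delta$ fixes $L$ pointwise and preserves $A_B$. There are elements $p_j,p_\tau\in G$ and a bijection $j\mapsto j'$ such that:
\begin{itemize}
\item $\theta(G_j)=p_jG_{j'}p_j^{-1}$;
\item if $y\in B_j\setminus\Delta$, then $j'=j$ and $\theta(y)\in p_jG_j\,y\,G_jp_j^{-1}$;
\item if $y\notin B\cup L$, then $\theta(y)=p_{\tau(y)}\,y\,p_{\tau(y^{-1})}^{-1}$.
\end{itemize}
\end{lm}
\begin{proof}
These properties are stable under composition and hold for permutations in $\aut_\Delta$. For $a\in\Delta$, every component of $\Gamma\setminus L$ not containing $a$ is a component of $\Gamma\setminus st(a)$. No $v\in L$ has $st(v)\subseteq st(a)$, as $a$ is not central. So they also hold for $\aut_{[a]}$, and Corollary~\ref{generation} concludes.
\end{proof}

An element of $\aut_\Delta$ fixing $B$ pointwise is a \emph{slide}. Slides correspond to arbitrary families $(p_\tau)$ in $G$. The goal of this section is the following.

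\begin{pro}\label{freeproduct}
Assume that $\Delta$ meets at least two components of $\Gamma\setminus L$. Let $w$ be minimal, of length $n$. There is a set of minimal tuples in $\aut_\Delta w$, of cardinality polynomial in $n$, with the following property. Every minimal tuple of $\aut_\Delta w$ is the image of one of them by some $\chi\in\aut_\Delta$ such that either:
\begin{enumerate}
\item $\chi$ preserves $A_{\Delta_1}$ and $A_{\Delta_2}$, for a partition of $\Delta$ into two non-empty saturated sets; or
\item $\chi$ preserves $A_{\Delta'}$ and $\chi(a)\in A_{\Delta'}\,a\,A_{\Delta'}$, for a free vertex $a$ and $\Delta'=\Delta\setminus\{a\}$.
\end{enumerate}
\end{pro}

We keep these assumptions until the end of the section.

\subsection{Lines and cuts}

Let $T_0$ be the following $G$-tree, with trivial edge stabilizers. It has an \emph{ordinary} vertex for each $g\in G$. This vertex is joined to $ga^{\pm1}$ for each free vertex $a$, to a \emph{block vertex} $gG_j$ for each $j$, and to a \emph{leaf} $(g,\tau)$ for each terminal $\tau$. Block vertices and leaves are the \emph{anchors}. Let $\Omega$ be the set of anchors and ends of $T_0$.

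The edges at an ordinary vertex are indexed by \emph{directions}: free letters $a^{\pm1}$, blocks, and terminals. Each letter $y$ outside $L$ has a direction $d(y)$, namely $y$ itself, its block, or $\tau(y)$. The \emph{branch} $\Br(g,d)\subseteq\Omega$ consists of the points seen from $g$ in the direction $d$. For $y$ outer, let $\omega(y)$ be the anchor adjacent to $1$ in the direction $d(y)$.

A \emph{cut} is a finite Boolean combination of branches. It is \emph{essential} if it is infinite and has infinite complement. The set of cuts does not depend on the free splitting of $G$ relative to the $G_j$ used to define it, since an equivariant map between two such trees crosses each edge finitely many times. So $\theta\in\aut_\Delta$ acts on $\Omega$ and on cuts, by $gG_j\mapsto\theta(g)p_jG_{j'}$ and $(g,\tau)\mapsto(\theta(g)p_\tau,\tau)$.

Represent $w$ by cyclically reduced words, and cut them at the outer letters. Each piece $yuy'$, with $y,y'$ outer and $u=hl\in G\times A_L$, defines \emph{lines} joining $g\,\omega(y^{-1})$ to $gh\,\omega(y')$, for $g\in G$. A cyclic word $hl\in G\times A_L$ with $h$ hyperbolic in $T_0$ defines lines joining the ends of $g\,\mathrm{Axis}(h)$, for $g\in G/\gen h$. We count lines with multiplicity and discard those with equal endpoints. The lines do not change under commutations, or under cancellations of letters that are not outer. Elements of $\aut_\Delta$ never cancel outer letters. So by Lemma~\ref{form}, $\theta$ maps the lines of $w$ to those of $\theta w$.

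For disjoint cuts, $e(P,Q)$ is the number of lines joining $P$ to $Q$. The \emph{weight} of $P$ is $c(P)=e(P,P^c)$. Branches have weight at most $2n$. Let $k\leq 2n$ be the least weight of an essential cut. It is the same for $w$ and for $\theta w$.

\begin{lm}[Minimal tuples display a lightest cut]\label{local}
Some essential cut of weight $k$ is either $\Br(1,a)$ for a free letter $a$, or a union of branches at $1$ which does not separate $\Br(1,a)$ from $\Br(1,a^{-1})$ for any free letter $a$.
\end{lm}
\begin{proof}
Let $P$ be an essential cut of weight $k$. The \emph{markers} of an ordinary vertex $g$ are the block vertices $gG_j$ and the ends $ga^{\pm\infty}$ for $a$ free. Two ordinary vertices that are adjacent, or adjacent to the same block vertex, share a marker. Every infinite cut contains a marker. So $P$ separates the markers of some ordinary vertex $r$.

Let $Y\ni r$ be the set of ordinary vertices of a finite subtree which \emph{supports} $P$, in the following sense. Each branch at a vertex of $Y$ not leading to $Y$ lies in $P$ or in $P^c$. At a block vertex $v$ with two neighbours in $Y$, each branch not leading to $Y$ lies on the same side as $v$. If $Y\neq\{r\}$, we will shrink $Y$ without increasing $c(P)$ and without changing the sides of the markers of $r$.

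Take a vertex $g$ of $Y$ farthest from $r$. We define a letter $b\in\Delta^\pm$ and a set $Y^+\subseteq Y$, replacing $P$ with $P^c$ if necessary.
\begin{itemize}
\item Suppose that the edge at $g$ toward $r$ leads to $gb^{-1}$, with $b$ free. Set $Y^+=\{g\}$, and assume $\Br(g,b)\subseteq P^c$. Let $H$ be the hyperplane between $gb^{-1}$ and $g$.
\item Otherwise that edge leads to a block vertex $v$. Assume $v\notin P$. Let $g_0$ be the neighbour of $v$ closest to $r$. Among the hyperplanes separating $g_0$ from another neighbour of $v$ in $Y$, choose $H$ whose halfspace $H^+\not\ni g_0$ is minimal. Let $Y^+$ be the set of neighbours of $v$ in $Y\cap H^+$. By minimality they are all adjacent to $H$, so that $H$ separates each $g\in Y^+$ from $gb^{-1}$, for one letter $b$.
\end{itemize}
Call a letter \emph{foreign} if it lies neither in $L$ nor in the component of $b$ in $\Gamma\setminus L$. Let $P^+$ be the union of the branches $\Br(g,d)\subseteq P$ with $g\in Y^+$ and $d$ the direction of a foreign letter. Then $P\setminus P^+$ is supported by $Y\setminus Y^+$, and $P^+$ contains no marker of $r$. It remains to prove
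\begin{equation}\label{peel}
e(P^+,P\setminus P^+)\leq e(P^+,P^c),
\end{equation}
which is equivalent to $c(P\setminus P^+)\leq c(P)$.

Cut the words of $w$ at foreign letters into \emph{passages} $yuy'$, going from the direction $d=d(y^{-1})$ to the direction $d'=d(y')$. For a set $D$ of foreign directions with indicator function $1_D$, some element of $\aut_{[b]}$ replaces each $u$ with $b^{1_D(d)}ub^{-1_D(d')}$. Call a passage \emph{neutral} if $u\in A_{lk(b)}$. The length of a neutral passage changes by at most $|1_D(d)-1_D(d')|$. For any passage it changes by at most $\epsilon(u)1_D(d)+\epsilon(u^{-1})1_D(d')$, where $\epsilon(u)=|bu|-|u|=\pm1$.

Let $f(d)$ be the number of $g\in Y^+$ with $\Br(g,d)\subseteq P^+$. Apply the minimality of $w$ to each set $D=\{f\geq m\}$, $m\geq1$, and add up. This gives
\[n_-\leq n_++n_0.\]
Here $n_\pm$ is the sum of $f(d)$ over non-neutral passages, read in both orientations, with $\epsilon(u)=\pm1$. The term $n_0$ is the sum of $|f(d)-f(d')|$ over unoriented neutral passages.

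The lines leaving $\Br(g,d)$ correspond bijectively to the oriented passages starting from $d$, except those with $d'=d$ and $u\in A_L$, which contribute nothing above. If $u$ contains an outer letter, the line ends at $v\in P^c$. Otherwise $u=hl\in G\times A_L$, and the line ends in $\Br(gh,d')$. Take $g\in Y^+$ and $\Br(g,d)\subseteq P^+$.
\begin{itemize}
\item The line can end in $P\setminus P^+$ only if $H$ separates $gh$ from $g$, in which case $\epsilon(u)=-1$. Hence $e(P^+,P\setminus P^+)\leq n_-$.
\item If the passage is not neutral and $\epsilon(u)=1$, the line ends in $P^c$. Indeed, when $u$ has no outer letter, $gh$ is on the same side of $H$ as $g$. It is not in $Y^+$, whose elements differ by $A_{lk(b)}$.
\item A neutral passage yields at least $|f(d)-f(d')|$ lines from $P^+$ to $P^c$. This is clear if $u$ contains an outer letter. Otherwise $g\mapsto gh$ permutes the vertices adjacent to $H$ on that side. At least $|f(d)-f(d')|$ of them have exactly one of $\Br(g,d)$, $\Br(gh,d')$ in $P^+$, and the other branch is then in $P^c$.
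\end{itemize}
So $n_++n_0\leq e(P^+,P^c)$, which proves \eqref{peel}.

In the end, after translating, $P$ is a union of branches at $1$. It is essential because it separates two markers. Suppose that it contains $\Br(1,b^{-1})$ but not $\Br(1,b)$, for a free letter $b$. The proof of \eqref{peel} with $Y^+=\{1\}$ gives $c(\Br(1,b^{-1}))\leq c(P)$, so this branch has weight $k$.
\end{proof}

Two cuts $P,Q$ \emph{cross} if their four \emph{corners} $P\cap Q$, $P\setminus Q$, $Q\setminus P$, $P^c\cap Q^c$ are infinite.

\begin{lm}[Uncrossing]\label{uncross}
Let $P$ be an essential cut of weight $k$, and $Q$ any cut.
\begin{enumerate}
\item If $P\setminus Q$ is infinite, $c(Q\setminus P)\leq c(Q)$. If $P\cap Q$ is infinite, $c(Q\cup P)\leq c(Q)$.
\item If $Q$ has weight $k$ and crosses $P$, no line joins opposite corners, and exactly $k/2$ lines join any two adjacent corners.
\end{enumerate}
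\end{lm}
\begin{proof}
We have $c(P)+c(Q)=c(P\setminus Q)+c(Q\setminus P)+2e(P\cap Q,P^c\cap Q^c)$. This identity and its analogue for $Q^c$ give (1). In the situation of (2), they show that all corners have weight $k$ and that no line joins opposite corners. The four remaining numbers of lines add up to $k$ in pairs, so they equal $k/2$.
\end{proof}

\subsection{Comparing two thin trees}

An \emph{anchored tree} is a non-trivial minimal $G$-tree $T$, without inversions, with trivial edge stabilizers and no vertex of valence two, together with an equivariant map from anchors to vertices. Extend this map to an equivariant map $T_0\to T$. Each edge midpoint has finite preimage, so each oriented edge of $T$ defines an essential cut, called a \emph{halfspace}. Each point of $\Omega$ is thereby located at a vertex or an end of $T$. We use the following elementary facts.
\begin{itemize}
\item The number of edge orbits of $T$ is bounded, by an Euler characteristic count.
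\item Two halfspaces of $T$ that contain a common vertex of $T$ have infinite intersection.
\item Every infinite cut contains a halfspace of $T$, by minimality.
\item For two cuts $P,Q$, only finitely many translates of $P$ form four non-empty corners with $Q$, since their supports must then share an ordinary vertex.
\end{itemize}

The anchored tree is \emph{thin} if all its halfspaces have weight $k$. A \emph{thin splitting} is a $G$-tree with a single, oriented, orbit of edges which admits a thin anchoring. It is determined by one of its halfspaces up to a finite set. By Lemma~\ref{local}, $w$ has a thin splitting which is \emph{standard}: it is $A_{\Delta_1}*A_{\Delta_2}$ for a partition of $\Delta$ into saturated sets, or the HNN extension of $A_{\Delta\setminus\{a\}}$ with free stable letter $a^{\pm1}$.

Fix a thin anchored tree $T$ with the largest possible number of edge orbits. Boundedly many thin splittings are collapses of $T$. Let $T'$ be a thin splitting which is not one of these.

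\begin{lm}\label{tight}
There is a thin anchoring of $T'$ for which every corner between a halfspace of $T$ and a halfspace of $T'$ is empty or infinite.
\end{lm}
\begin{proof}
Start from any thin anchoring. Finite cuts consist of leaves. Call a halfspace $Q$ of $T'$ \emph{wrong} for a leaf $\omega$ if $\omega\in P\cap Q$ for some halfspace $P$ of $T$ with $P\cap Q$ finite. The three other corners are then infinite, since $T'$ is not a collapse of $T$. So each $Q$ is wrong for finitely many leaves, and each leaf has finitely many wrong halfspaces. Two halfspaces that are wrong for $\omega$ are nested: otherwise they would cover $\Omega$, and two halfspaces of $T$ containing $\omega$ would have finite intersection. Thus the corresponding edges form a path issuing from the position of $\omega$. Move $\omega$ to its other end.

The effect on $Q$ is to remove the halfspaces $P$ of $T$ with $P\cap Q$ finite, and to add those with $P\setminus Q$ finite. No point is both removed and added, and only finitely many of these operations change $Q$. By Lemma~\ref{uncross}(1), none of them increases the weight.
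\end{proof}

Use this anchoring. Let $C\subseteq T\times T'$ be the subcomplex spanned by the vertices $(x,x')$ such that every halfspace containing $x$ meets every halfspace containing $x'$. This is the cube complex dual to the two families of halfspaces (\cite{sageev}), or Guirardel's core (\cite{core}). It is a $\cat$ square complex. Its hyperplanes correspond to the edges of $T$ and $T'$, and its squares to crossing pairs. The fibres of both projections are non-empty trees. The quotient $C/G$ is finite, edges and squares have trivial stabilizers, and every anchor is located at a vertex of $C$.

\begin{lm}\label{elliptic}
Every vertex stabilizer $G_x$ of $T$ fixes a vertex of $T'$.
\end{lm}
\begin{proof}
Otherwise, take an edge of the minimal $G_x$-subtree of $T'$, with halfspace $Q$. This edge lies in the fibre $C_x$ of $C$ over $x$. Collapsing the other $G_x$-orbits of edges in $C_x$ gives a non-trivial free splitting of $G_x$. Blow up $x$ by this splitting. Attach each edge of $T$ at $x$, equivariantly, to the image of a vertex of its own fibre, and keep the anchors at $x$ in their positions in $C_x$. The halfspace of the new edge is obtained from $Q$ by adding or removing each of the finitely many branches of $T$ at $x$ that cross $Q$. These branches are disjoint, so by Lemma~\ref{uncross}(1) its weight is at most $k$. We get a thin tree with one more orbit of edges, a contradiction.
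\end{proof}

\begin{lm}\label{few}
Assume $k>0$, and let $N$ be bounded. There are polynomially many thin splittings whose halfspaces each cross at most $N$ edges of $T$.
\end{lm}
\begin{proof}
We may discard the collapses of $T$. Let $T'$ be such a splitting, anchored as above, and $Q$ a halfspace. The fibre of $C$ over the corresponding edge is a subtree $\gamma\subseteq T$, made of the at most $N$ edges crossing $Q$ (a single vertex if there are none). Each branch of $T$ hanging from $\gamma$ lies in $Q$ or in $Q^c$. The tree $\gamma$ and the sides of these branches determine $Q$ up to a finite set. At a vertex of $\gamma$ with trivial stabilizer, the valence is bounded, and so is the number of choices.

Let $x\in\gamma$ have non-trivial stabilizer. Let $Q_x\in\{Q,Q^c\}$ be the side that does not contain the vertex of $T'$ fixed by $G_x$. Its $G_x$-translates are pairwise disjoint. Let $F$ be the set of branches of $T$ at $x$ that meet $Q_x$, together with the leaves of $Q_x$ located at $x$. Apart from the at most $N$ branches crossing $Q$, the set $F$ has at most one element in each $G_x$-orbit. So it has bounded cardinality. The part of $Q_x$ outside $\bigcup F$ is a cut located at $x$, hence finite, hence empty. Therefore $\bigcup F$ is the union of $Q_x$ and of the crossing branches, and has weight at most $k$ by Lemma~\ref{uncross}(1).

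Say that two elements of $F$ are adjacent if a line joins them. All the branches in $F$ lie in one connected component. Otherwise $\bigcup F$ would split into two essential cuts with no line between them, and would have weight at least $2k>k$. At most $2n$ lines leave each element of $F$. So once one branch in $F$ is known, there are polynomially many possibilities for the others.

Up to translation, there are boundedly many choices for a first vertex of $\gamma$ and one branch of its set $F$, if it has one. At each later vertex, the branch through which we arrive crosses $Q$, so it belongs to $F$. Proceeding along $\gamma$ gives the result.
\end{proof}

\subsection{Using the stabilizer}

Let $Stab(w)$ denote the stabilizer of $w$ in $\aut_\Delta$. It permutes the thin splittings.

\begin{lm}\label{lift}
Let $\mathcal E$ be a $G$-set, with an equivariant map from anchors to $\mathcal E$. Assume that anchors joined by a line have the same image, and that for each cyclic word $hl\in G\times A_L$ of $w$, $h$ fixes a point of $\mathcal E$. Let $\varphi\in\aut(G)$ and $(p_E)_{E\in\mathcal E}$ in $G$ satisfy $p_{gE}=\varphi(g)p_Eg^{-1}$ for all $g$ and $E$. Then $\varphi$ extends to an element of $Stab(w)$.
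\end{lm}
\begin{proof}
On the stabilizer of $E$, $\varphi$ is the conjugation by $p_E$. For an anchor $\omega$ with image $E$, write $p_\omega=p_E$. Extend $\varphi$ by fixing $L$ and sending each outer letter $y$ to $p_{\omega(y)}\,y\,p_{\omega(y^{-1})}^{-1}$. This is a conjugation on each block, so the relations are preserved. The same construction for $\varphi^{-1}$ provides an inverse. For a piece $y\,hl\,y'$ of $w$, the anchors $\omega(y^{-1})$ and $h\,\omega(y')$ have the same image. Hence $p_{\omega(y^{-1})}^{-1}\varphi(h)p_{\omega(y')}=h$, and the piece is unchanged. Words without outer letters are mapped to conjugates.
\end{proof}

\begin{lm}\label{orbits}
The thin splittings form polynomially many $Stab(w)$-orbits.
\end{lm}
\begin{proof}
Let $T'$ be a thin splitting which is not a collapse of $T$.

\emph{Assume first $k=0$.} No line crosses an edge of $T$. Write $G=G_{x_1}*\dots*G_{x_m}*F_s$, where the $G_{x_i}$ represent the non-trivial vertex stabilizers of $T$ and $F_s$ is free. By Lemma~\ref{elliptic} and the Kurosh theorem, each vertex group of $T'$ is a free product of conjugates of some $G_{x_i}$ and of a free group. So there is an automorphism $\varphi$ of $G$, acting on each $G_{x_i}$ as a conjugation, which sends $T'$ to one of a bounded number of splittings adapted to the fixed decomposition. Lemma~\ref{lift}, with $\mathcal E$ the vertex set of $T$, extends $\varphi$ to an element of $Stab(w)$.

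\emph{Assume now $k>0$.} By Lemma~\ref{uncross}(2), no line crosses two transverse hyperplanes of $C$. So each line follows a unique geodesic edge path in $C$. A hyperplane is a finite tree, and each of the $k$ lines crossing it does so at one of its vertices. By the same lemma, each edge of this tree has $k/2$ of the lines on either side. Thus the tree is a path, and the lines cross it only at its endpoints. In other words, \emph{each edge of $C$ lies in at most two squares, and no line uses an edge lying in two squares.}

Glue the squares of $C/G$ along their common edges. This gives a compact surface $S_0$, possibly disconnected or non-orientable. The complex $C/G$ is obtained from $S_0$ by identifying vertices and adding the edges that lie in no square. Each hyperplane of $C/G$ is either the midpoint of one of these edges or a properly embedded arc in $S_0$. There are boundedly many hyperplanes, so $S_0$ has boundedly many components and boundary edges. The group $G$ surjects onto $\pi_1(C/G)$. So the first Betti number of $S_0$ modulo $2$ and the number of vertex identifications are bounded as well.

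Call an interior vertex of $S_0$ \emph{special} if it is identified with another one, meets an added edge, carries an anchor, or has a non-trivial stabilizer. By Lemma~\ref{elliptic}, at most one vertex of $C$ with non-trivial stabilizer lies above each vertex of $T$. So there are boundedly many special vertices. Remove from $S_0$ an open collar of the boundary and small open discs around the special vertices. The result is a compact surface $S$ of bounded topological type, embedded in $C/G$. Its preimage $\widetilde S\subseteq C$ contains no anchor and no point with non-trivial stabilizer, and is disjoint from the lines.

If the hyperplane coming from $T'$ misses $S$, it crosses no edge of $T$. Otherwise it is an arc $\beta$ in $S$. The hyperplanes coming from $T$ form a bounded number of disjoint arcs. Up to homeomorphism, there are boundedly many possibilities for $S$ with these arcs and the endpoints of $\beta$. For each of them, the arcs with these endpoints form finitely many orbits under homeomorphisms fixing $\partial S$ pointwise, by the classification of surfaces. So some such homeomorphism $f$ sends $\beta$ to an arc meeting the arcs of $T$ in at most $N$ points, with $N$ bounded.

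The curves of $\partial S$ decompose $G$ as a graph of groups. Extending $f$ by the identity on the pieces outside $S$, and on their groups, gives an automorphism $\varphi$ of $G$ and a $\varphi$-equivariant homeomorphism of $C$. On each component $E$ of $C\setminus\widetilde S$, this homeomorphism agrees with an element $p_E\in G$, and $p_{gE}=\varphi(g)p_Eg^{-1}$. Every line stays in one component, and every element of $G$ that is elliptic in $C$ or has a line as its axis preserves a component. By Lemma~\ref{lift}, $\varphi$ extends to an element of $Stab(w)$. The image of $T'$ is the thin splitting dual to $f(\beta)$. Disjoint separating arcs in $C$ define cuts that do not cross. So the halfspaces of this splitting cross at most $N$ edges of $T$, and Lemma~\ref{few} concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{freeproduct}]
For each level $\theta\in\aut_\Delta$, Lemma~\ref{local} provides a standard splitting $s$ which is thin for $\theta w$. Then $\theta^{-1}s$ is thin for $w$. Sort the automorphisms $\theta$ according to $s$ and to the $Stab(w)$-orbit of $\theta^{-1}s$. By Lemma~\ref{orbits}, this gives polynomially many families. Choose $\theta_0$ in each of them. For $\theta$ in the same family, $\theta^{-1}s=\kappa\theta_0^{-1}s$ with $\kappa\in Stab(w)$. The automorphism $\chi=\theta\kappa\theta_0^{-1}$ sends $\theta_0w$ to $\theta w$ and preserves $s$ with its orientation. After composing with a conjugation by an element of $G$, it fixes the base edge of $s$. It then satisfies (1) or (2).
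\end{proof}

\section{Minimal tuples in an orbit}\label{main}

\begin{pro}\label{induction}
Let $\Delta\subseteq V$ be saturated, and $w$ minimal. The number of minimal tuples in $\aut_\Delta w$ is polynomial in $|w|$.
\end{pro}
\begin{proof}
We argue by induction on $|\Delta|$. If $\Delta$ is empty or a single class, this is Lemma~\ref{oneclass}. Otherwise, call a \emph{step} the passage from a minimal tuple $z$ to its image by a permutation, or to a minimal tuple in $\aut_{\Delta'}z$ for some saturated $\Delta'\subsetneq\Delta$. By induction, a bounded number of steps from a given tuple reaches polynomially many tuples. Let $\theta\in\aut_\Delta$ be level.

\medskip
\emph{Case 1: $\Delta$ has a central vertex.} Choose a central vertex $a$ with maximal star, and set $Z=[a]$. For $b\in\Delta\setminus Z$ we have $st(a)\not\subseteq st(b)$, so $\aut_{[b]}$ fixes $Z$ pointwise. Elements of $\aut_Z$ multiply each element of $A_\Delta$ by an element of the central subgroup $A_Z$. It follows that $\aut_{[b]}$ normalizes $\aut_Z$. By Corollary~\ref{generation}, up to a permutation, $\theta=\alpha\psi=\psi\alpha'$ with $\alpha,\alpha'\in\aut_Z$ and $\psi\in\aut_{\Delta\setminus Z}$. Since $w$ is minimal,
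\[|\theta w|_Z=|\alpha'w|_Z\geq|w|_Z\qquad\text{and}\qquad|\theta w|_{V\setminus Z}=|\psi w|_{V\setminus Z}\geq|w|_{V\setminus Z}.\]
Both are equalities, because $\theta$ is level. So $\psi$ is level, and $\theta w$ is reached in three steps.

\medskip
From now on $\Delta$ has no central vertex, and we use the notation of Section~\ref{thin}. For $x\in B$, the set $\Delta\cap st(x)$ is saturated and \emph{proper} in $\Delta$. We first reduce to the case where $\theta$ is straight on at least one vertex of each component of $B$.

\medskip
\emph{Case 2: $B$ is disconnected.} By Proposition~\ref{freeproduct}, at the cost of polynomially many choices for $w$, we may assume that $\theta$ satisfies (1) or (2) of that statement. In the first case, apply Lemma~\ref{extend}(1) with $E'=\Delta'=\Delta_1$, and then with $E=\Delta_1$ and $E'=\Delta'=\Delta_2$. In the second case, apply Lemma~\ref{extend}(2). After at most two steps, $\theta$ is straight on $\Delta$.

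\medskip
\emph{Case 3: $B$ is connected.} Choose $a\in\Delta$. Composing with a conjugation by an element of $G$, assume that $g=\theta^{-1}(a)$ is cyclically reduced. Let $\Delta'$ be the union of the classes meeting $\supp(g)$. We claim that $\Delta'\neq\Delta$. Otherwise, no $x\in B$ has $\supp(g)\subseteq st(x)$, since this would force $\Delta\subseteq st(x)$. So the centralizer of $g$ in $A_B$ is $\ZZ^r$, where $r$ is the number of join factors of $\supp(g)$. This centralizer is isomorphic to $A_{st(a)\cap B}$. Hence $st(a)\cap B$ is a clique, and $r\geq2$ because $a$ has a neighbour in $B$. Write $\supp(g)$ as a join of $J_1$ and $J_2$, with $J_1$ meeting $[a]$. Then $J_2\subseteq st(a)\cap B$ is a clique, and any $x\in J_2$ has $\supp(g)\subseteq st(x)$, a contradiction. By Lemma~\ref{extend}(1), after one step $\theta$ is straight on $\{a\}$.

\medskip
\emph{End of Cases 2 and 3.} Assume that $\theta$ is straight on $E\subseteq B$, and let $y\in B\setminus E$ be adjacent to some $x\in E$. Then $\theta^{-1}(x)=x_1^{\pm1}$ with $x_1\in B$, and $\theta^{-1}(y)$ lies in the centralizer $A_{st(x_1)}$. Apply Lemma~\ref{extend}(1) with $E'=\{y\}$ and $\Delta'=\Delta\cap st(x_1)$: after one step, $\theta$ is straight on $E\cup\{y\}$. After at most $|B|$ steps, $\theta$ is straight on $B$. Its restriction to $A_B$ is then a permutation fixing $B\setminus\Delta$. This extends by the identity to a permutation of $A_\Gamma$, because all vertices of $\Delta$ have the same neighbours outside $B$. Up to this permutation, $\theta$ is a slide.

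It remains to count the minimal images of a minimal tuple $z$ under slides. Cut its words at the letters outside $B\cup L$. Let $\Xi$ be the graph whose vertices are the terminals, with an edge from $\tau(y^{-1})$ to $\tau(y')$ labelled $u$ for each piece $yuy'$. The slide with parameters $p$ replaces this labelling $g$ with $g^p$, and fixes the words that were not cut. Letters outside $\Delta$ do not cancel, and letters of $\Delta$ cannot cancel across $y$ or $y'$. So the length of the tuple changes by exactly $|g^p|-|g|$. Proposition~\ref{sliding} gives a polynomial bound.
\end{proof}

Taking $\Delta=V$ gives the first main theorem.

\begin{thm}\label{count}
For every finite simple graph $\Gamma$, there is a constant $C$ such that the $\aut(A_\Gamma)$-orbit of any tuple $w$ of conjugacy classes contains at most $C(|w|+1)^C$ minimal tuples.
\end{thm}

\begin{thm}\label{algorithm}
For every finite simple graph $\Gamma$, there is a polynomial-time algorithm which, given two tuples of conjugacy classes of $A_\Gamma$, finds an automorphism sending the first to the second or reports that none exists.
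\end{thm}
\begin{proof}
Let $n$ be the size of the input. List the permutations, and the Whitehead automorphisms whose parameters satisfy the bound of Lemma~\ref{oneclass}. This list has polynomial size, and each of its members can be applied to a tuple in polynomial time. By Theorem~\ref{day} and Lemma~\ref{oneclass}, a tuple of length at most $n$ which is not minimal is shortened by a member of the list. So both tuples can be made minimal in at most $n$ rounds. By the same results, the minimal tuples of an orbit form a connected graph under the members of the list. Explore this graph starting from the first tuple, comparing tuples by solving the conjugacy problem, and check whether the second tuple appears. By Theorem~\ref{count}, the graph has polynomial size. The automorphism is returned as a product of members of the list.
\end{proof}

For a family $\mathcal G$ of subsets of $V$, let $\aut(A_\Gamma;\mathcal G)$ be the group of automorphisms preserving the conjugacy class of $A_\Lambda$ for each $\Lambda\in\mathcal G$. Recall that $\uaut(A_\Gamma)$ is generated by permutations, partial conjugations, and \emph{folds} $x\mapsto xy$ with $lk(x)\subseteq lk(y)$.

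\begin{cor}\label{variants}
Theorems~\ref{count} and \ref{algorithm} hold for $\aut(A_\Gamma;\mathcal G)$ and for $\uaut(A_\Gamma)$, minimality being taken in the corresponding orbits. Theorem~\ref{algorithm} also holds for tuples of elements under $\aut(A_\Gamma)$.
\end{cor}
\begin{proof}
Let $\widehat\Gamma$ be obtained by adding a vertex $c_\Lambda$ with link $\Lambda$ for each $\Lambda\in\mathcal G$. Every element of $\aut(A_\Gamma;\mathcal G)$ extends to an automorphism of $A_{\widehat\Gamma}$ fixing the conjugacy class of each $c_\Lambda$. Conversely, such an automorphism descends to the quotient $A_\Gamma$ by the normal closure of the $c_\Lambda$. The result lies in $\aut(A_\Gamma;\mathcal G)$, because $A_\Lambda$ is the image of the centralizer of $c_\Lambda$. So the orbit problem for $w$ reduces to the one in $A_{\widehat\Gamma}$ for the tuple $\widehat w$ made of $w$ and of $|w|+1$ copies of the conjugacy class of each $c_\Lambda$.

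If $w$ is minimal in its $\aut(A_\Gamma;\mathcal G)$-orbit, then $\widehat w$ is minimal. Indeed, an automorphism shortening $\widehat w$ sends each $c_\Lambda$ to a conjugate of a letter. By the result of Laurence quoted in Section~\ref{background}, after composing with a permutation it fixes their conjugacy classes. It then descends to an automorphism shortening $w$. This gives the bound for $\aut(A_\Gamma;\mathcal G)$.

Now let $\mathcal G$ consist of the sets $N_v=\{x\mid lk(v)\subseteq lk(x)\}$. Inversions and folds lie in $\aut(A_\Gamma;\mathcal G)$. So does a partial conjugation by $y$. This is clear for $N_v$ if $y\in N_v$ or $y\in lk(v)$. Otherwise, $N_v\setminus st(y)$ lies in a single component of $\Gamma\setminus st(y)$, that of a vertex of $lk(v)\setminus lk(y)$.

Conversely, let $\varphi\in\aut(A_\Gamma;\mathcal G)$, and let $\sigma$ be given by the result of Laurence. Then $\sigma(v)\in N_v$, so $\sigma(v)$ and $v$ have the same link, and $\sigma$ preserves each $N_v$. The cyclic reduction of $\varphi\sigma^{-1}(v)$ involves $v$ and has support in $N_v$, where $v$ is isolated. So this support is not a non-trivial join. An automorphism with these two properties for every $v$ is untwisted, by results of Laurence and Fioravanti (\cite{laurence}, \cite{fioravanti}; see \cite{relative}, Proposition~2.7). Thus $\uaut(A_\Gamma)$ is the product of the finite group of permutations and of $\aut(A_\Gamma;\mathcal G)$, and both theorems follow for it.

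Finally, two tuples of elements $(g_i)$, $(g'_i)$ are equivalent under $\aut(A_\Gamma)$ if and only if the tuples of conjugacy classes of $(t,tg_1,tg_2,\dots)$ and $(t,tg'_1,tg'_2,\dots)$ are equivalent under $\aut(A_\Gamma*\gen t;\{V\})$. Indeed, up to conjugation, an automorphism preserving the conjugacy classes of $A_\Gamma$ and of $t$ preserves $A_\Gamma$ and fixes $t$.
\end{proof}

\begin{cor}\label{spine}
Let $w$ be a tuple of conjugacy classes, and let $K_w\subseteq K_\Gamma$ be the union of the stars of the marked Salvetti complexes in which $w$ is shortest. Modulo the stabilizer of $w$ in $\unt(A_\Gamma)$, the number of simplices of $K_w$ is bounded by a polynomial in $|w|$ depending only on $\Gamma$.
\end{cor}
\begin{proof}
The marked Salvetti complexes form one $\unt(A_\Gamma)$-orbit of vertices of the locally finite complex $K_\Gamma$ (\cite{csv}, \cite{spatial}). Reading $w$ in one of them gives a tuple in its untwisted orbit. Two marked Salvetti complexes in which $w$ reads the same differ by the stabilizer of $w$. Corollary~\ref{variants} therefore bounds the number of orbits of stars in $K_w$, and each star has boundedly many simplices.
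\end{proof}

\end{document}
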